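\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}\def\Q{\mathbb Q}
\def\eps{\varepsilon}\def\indc{\mathbf 1}
\def\cL{\mathcal L}\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cK{\mathcal K}
\def\cR{\mathcal R}\def\cE{\mathcal E}\def\cN{\mathcal N}\def\cY{\mathcal Y}
\def\cD{\mathcal D}\def\cO{\mathcal O}\def\cV{\mathcal V}
\def\Var{\operatorname{Var}}\def\Div{\operatorname{div}}

\begin{document}

\title[Derivation of the Stokes-Einstein relation]{Derivation of the Stokes-Einstein relation for a macroscopic particle in a rarefied gas of hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
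We study a rigid body of macroscopic size and mass, free to translate and rotate in a three-dimensional gas of hard spheres at equilibrium. The atoms collide elastically with one another. The body is permeable and scatters diffusely the atoms which cross it. In the Boltzmann-Grad limit we prove, for all times, that its velocity solves a generalized Langevin equation whose memory kernel is given by the linearized Boltzmann equation. Letting then the Knudsen number vanish, we obtain the Basset memory force and, for large times, a Brownian motion. For a ball, the diffusion coefficient is Einstein's $k_BT/6\pi\eta a$, where $\eta$ is the viscosity of the hard sphere gas.

The proof combines a change of measure, which freezes the body, with an approximation of the fluctuations by observables of finitely many atoms, which can be iterated in time.
\end{abstract}

\maketitle

\section{Introduction}

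Einstein's theory \cite{Ein} predicts that a body suspended in a fluid diffuses, and that for a ball of radius $a$ the diffusion coefficient is
\begin{equation}\label{SE}
D=\frac{k_BT}{6\pi\eta a}\,,
\end{equation}
where $\eta$ is the viscosity of the fluid. Diffusion has been derived from particle systems in several regimes. Holley \cite{Hol} and D\"urr, Goldstein and Lebowitz \cite{DGL1,DGL2} obtained an Ornstein-Uhlenbeck process for a heavy body in an ideal gas. Bodineau, Gallagher and Saint-Raymond \cite{BGSR} did so in a gas of interacting discs, for a body slightly larger than the atoms; see also \cite{BGSR1,BL} for related models. In these limits an atom which has met the body never acts on it again, and the viscosity plays no role. Formula \eqref{SE} belongs to the opposite regime, where the body is larger than the mean free path and sets the gas in motion. This regime is well understood in physics \cite{Zw,HM,vBD}, and the flow past a fixed obstacle has been studied at the level of the Boltzmann equation \cite{EGM}. We know of no rigorous derivation of \eqref{SE} from a particle system.

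The conclusion of \cite{BGSR} points to the missing step: to treat a macroscopic body, in three dimensions. The motion of such a body is driven by the fluctuations of the gas. For a gas with no body in it, these were described in \cite{BLLS} for short times, and in \cite{BGSS1,BGSS2,BGSS3,LB} for long times at equilibrium. Away from equilibrium, the Boltzmann equation and its fluctuations have now been derived on the lifespan of regular solutions \cite{DHM,OAI}. A mobile body brings a new difficulty. It meets a positive fraction of the atoms, and each encounter perturbs all the later ones. Collisions amplify these perturbations, so the dynamics does not split into finite clusters, even for short times.

In this paper we derive the motion of a macroscopic body for all times, and we deduce \eqref{SE}. The gas is made of deterministic hard spheres. The body is permeable, in the spirit of \cite{DB}, and its interaction with the atoms is random: it is a volume version of Maxwell's diffuse reflection. The impenetrable body with specular reflection of \cite{BGSR} is \emph{not} covered.

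\subsection{The microscopic model}
The atoms have mass $1$ and diameter $\eps$, and move in $\T=(\R/L\mathbb Z)^3$, identified with $[-L/2,L/2)^3$. Their density is a large parameter $\mu$.

The body has mass $\mu m$ and inertia tensor $\mu I_0$, where $m>0$ and $I_0$ is positive definite. Its shape is given by a scattering rate $\sigma\ge0$, with $\sigma\not\equiv0$, $\sqrt\sigma\in C^2(\R^3)$, and compact support in $\{|y|<L/2\}$. We set $\Sigma:=\{\sigma>0\}$; no convexity is assumed. The state of the body consists of its center of mass $X$, its orientation $R\in SO(3)$, and its linear and angular velocities $U=(V,\Omega)\in\R^6$. We write
$$B(y)U:=V+\Omega\times y\,,\qquad \cI_R:=\operatorname{diag}(m\,\mathrm{Id},RI_0R^T)\,,\qquad \cI:=\cI_{\mathrm{Id}}\,.$$
Thus $B(y)U$ is the velocity of the point $X+y$, and $B(y)^TJ=(J,y\times J)$.

\subsection{Laws of motion}
The atoms move in straight lines and collide elastically with one another. The body follows the free rigid motion. In addition, an atom with position $x=X+y$ and velocity $v$ is scattered at rate $\sigma(R^{-1}y)$. Its velocity then becomes $v'$, and the body receives the opposite impulse:
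\begin{equation}\label{impulse}
\mu\cI_R(U'-U)=B(y)^T(v-v')\,.
\end{equation}
The density of $v'$ is proportional to the Boltzmann weight, at temperature $1$, of the kinetic energy after scattering. Explicitly, $v'$ is Gaussian with
\begin{equation}\label{scatt}
\text{mean }(1+\mathsf a)^{-1}\big(B(y)U+\mathsf av\big)\quad\text{and covariance }(1+\mathsf a)^{-1},
\end{equation}
where $\mathsf a:=\mu^{-1}B(y)\cI_R^{-1}B(y)^T$. This rule conserves momentum and angular momentum, and preserves the Maxwellian distribution. The law of the gas stays absolutely continuous, so the dynamics is almost surely well defined \cite{Ale}.

\subsection{Scalings and initial data}
We work in the Boltzmann-Grad scaling
$$\mu\eps^2=\alpha\,,$$
where $1/\alpha$ is the Knudsen number. Let $M(v):=(2\pi)^{-3/2}e^{-|v|^2/2}$. A configuration is \emph{admissible} if its atoms are at mutual distances larger than $\eps$. Initially the gas has the grand canonical Gibbs distribution: it is a Poisson process of intensity $\mu\,dx\,M(v)dv$, conditioned to be admissible. The thermal velocity of the body is of order $\mu^{-1/2}$, so we set
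$$W^\eps(t):=\sqrt\mu\,U(t)\,,\qquad Y^\eps(t):=\int_0^tW^\eps\,.$$
The first three components of $Y^\eps$ are $\sqrt\mu X$. We take $X(0)=0$, $R(0)=\mathrm{Id}$, and $W^\eps(0)=W_0$, a centered Gaussian vector of covariance $\cI^{-1}$ independent of the gas. The law of the system is denoted by $\P_\eps$.

\subsection{Main results}
Let $L^2_M:=L^2(\T\times\R^3,dx\,Mdv)$, with scalar product $\langle\cdot,\cdot\rangle$. The linearized collision operator is
$$\cL g(v):=\int_{\mathbb S^2\times\R^3}\big((v_*-v)\cdot\omega\big)_+\big(g(v')+g(v'_*)-g(v)-g(v_*)\big)M(v_*)\,d\omega\,dv_*\,,$$
where $v',v_*'$ are the velocities after an elastic collision in the direction $\omega$. It is self-adjoint and nonpositive, with kernel spanned by $1,v,|v|^2$ and a spectral gap. It is a bounded perturbation of the multiplication by a negative function of size $1+|v|$ (see \cite{CIP}). Hence
$$\cG g:=-v\cdot\nabla_xg+\alpha\cL g-\sigma(x)(g-\rho_g)\,,\qquad \rho_g:=\int gM\,dv\,,$$
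generates a contraction semigroup on $L^2_M$, with domain $\{g:\ (1+|v|)g,\ v\cdot\nabla_xg\in L^2_M\}$. Set
$$b(x,v):=\sigma(x)B(x)^Tv\in\R^6,\qquad \Gamma:=\int\sigma B^TB\,dx\,,\qquad \cK_{ij}(t):=\langle e^{t\cG}b_i,b_j\rangle\,.$$
The matrix $\Gamma$ is positive definite. The matrix $\cK(t)$ is symmetric, because $v\mapsto-v$ conjugates $\cG$ to its adjoint.

\begin{Thm}\label{thm1}
Fix $\alpha,L,\sigma,\cI$. For every $T>0$, the process $W^\eps$ converges in law in $D([0,T])$, as $\eps\to0$, to the solution of
\begin{equation}\label{GLE}
\cI\,dW(t)=-\Gamma W(t)\,dt+\Big(\int_0^t\cK(t-s)W(s)\,ds\Big)dt+dF(t)\,,\qquad W(0)=W_0\,.
\end{equation}
Here $F$ is a continuous centered Gaussian process, independent of $W_0$, with
\begin{equation}\label{FDT}
\E\big[F(t)F(s)^T\big]=2\Gamma\,(t\wedge s)-\int_0^t\!\!\int_0^s\cK(|t'-s'|)\,ds'dt'\,.
\end{equation}
The process $W$ is stationary, and $C(t):=\E[W(t)W(0)^T]$ satisfies, for $\lambda>0$,
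\begin{equation}\label{Lap}
\int_0^\infty e^{-\lambda t}C(t)\,dt=\big(\lambda\cI+\gamma(\lambda)\big)^{-1},\qquad \gamma(\lambda):=\Gamma-\int_0^\infty e^{-\lambda t}\cK(t)\,dt\,.
\end{equation}
\end{Thm}

Without $\cK$, equation \eqref{GLE} would define an Ornstein-Uhlenbeck process as in \cite{DGL2,BGSR}. The kernel $\cK$ is the effect of the recollisions, direct or through other atoms, which here survive in the limit.

We next let the mean free path vanish. Let $\mathsf A(v):=v\otimes v-\frac13|v|^2\mathrm{Id}$, and let $\tilde{\mathsf A}$ be the solution of $-\cL\tilde{\mathsf A}=\mathsf A$ orthogonal to $\operatorname{Ker}\cL$. The viscosity coefficient is $\nu:=\frac1{10}\int\mathsf A:\tilde{\mathsf A}\,Mdv$. For $s\ge0$, the Stokes resistance of $\Sigma$ is the symmetric matrix $\cR(s)$ defined by
\begin{equation}\label{resist}
U\cdot\cR(s)U:=\inf\Big\{\int_{\R^3}s|u|^2+\nu|\nabla u|^2\ :\ u\in H^1,\ \Div u=0,\ u=B(\cdot)U\text{ on }\Sigma\Big\}.
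\end{equation}

\begin{Thm}\label{thm2}
Let $Y(t):=\int_0^tW$, with $W$ as in Theorem~\ref{thm1}. As $\alpha\to\infty$ and then $L\to\infty$, the process $\alpha^{-1}Y(\alpha t)$ converges in law, locally uniformly, to a centered Gaussian process $\cY$ with stationary increments, such that
\begin{equation}\label{hydro}
\int_0^\infty e^{-st}\,\E\big[\cY(t)\cY(t)^T\big]dt=\frac2{s^2}\big(s\cI+\cR(s)\big)^{-1}.
\end{equation}
As $\theta\to\infty$, the process $\theta^{-1/2}\cY(\theta t)$ converges in law to a Brownian motion in $\R^6$ with covariance $2\cR(0)^{-1}t$.
\end{Thm}

The limit depends on $\sigma$ only through $\Sigma$: the body behaves as a solid with a no-slip boundary, however small the scattering rate. When $\Sigma$ is the ball of radius $a$ centered at $0$, the minimizer is Stokes' flow around an oscillating sphere \cite[\S24]{LL}. The translational part of $\cR$ is then
$$6\pi\nu a+6\pi a^2\sqrt{\nu s}+2\pi a^3s\,.$$
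These terms are the Stokes drag, the Basset force (responsible for the $t^{-3/2}$ tail of the velocity correlations \cite{HM}), and the mass of the gas carried along, inside and outside the body. The dynamic viscosity of the gas is $\eta=\mu\nu/\alpha=\nu/\eps^2$. In the original variables the diffusion coefficient of $X$ is therefore
$$D=\frac\alpha\mu\,\frac1{6\pi\nu a}=\frac1{6\pi\eta a}\,,$$
which is \eqref{SE} with $k_BT=1$. The rotational coefficient is $1/(8\pi\eta a^3)$. By diagonal extraction, the four limits can be taken jointly, with $\alpha,L,\theta$ diverging slowly as $\eps\to0$.

\section{Formal asymptotics and structure of the proof}

\subsection{Linear response}
The scattered atoms have mean velocity close to $\mu^{-1/2}BW$. If the density of the gas is $\mu M(1+\mu^{-1/2}g)$, one thus expects $\partial_tg=\cG g+b\cdot W$, and a mean force $\langle b,g\rangle-\Gamma W$ on the body. Eliminating $g$ gives the drift in \eqref{GLE}. The point is to justify this at the scale of the fluctuations.

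\subsection{The frozen dynamics}
In the \emph{frozen dynamics}, whose law is denoted by $\Q_\eps$, an atom at $x$ is scattered at rate $\sigma(x)$, and its new velocity has law $M$. The gas then ignores the motion of the body.

We realize this process as a flow. Each atom carries a \emph{clock}, which is a Poisson process on $\R\times[0,\max\sigma]\times\R^3$ of intensity $dt\,d\vartheta\,M(w)dw$. Its points are called \emph{rings}. A ring $(t,\vartheta,w)$ is \emph{accepted} if $\vartheta<\sigma(x(t))$, and the velocity of the atom is then exchanged with $w$. Clocks are shifted so that the present time is always $0$.

We write $z$ for the position, velocity and clock of an atom, and $dz$ for the product of $dx\,Mdv$ with the law of the clock. We obtain an invertible flow $\Phi_t$ on finite admissible configurations, which preserves $dz^{\otimes n}$. It therefore preserves the Gibbs measure with independent clocks. We denote by $\xi$ a configuration with this law, and by $\E$ the expectation. For a functional $A$ and a function $h$ of one atom, set
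$$\widehat A:=\mu^{-1/2}(A-\E A)\,,\qquad \zeta_t(h):=\mu^{-1/2}\Big(\sum_{z\in\Phi_t\xi}h(z)-\E\sum_{z\in\xi}h(z)\Big).$$

\begin{Thm}\label{thm3}
Let $t_1,\dots,t_p\ge0$, and let $h_1,\dots,h_p\in L^2(dz)$ be independent of the past rings. Along any sequence $\eps\to0$ for which the covariance of $(\zeta_{t_j}(h_j))_{j\le p}$ converges, this vector converges in law to the centered Gaussian vector with the limiting covariance. Moreover, for $g,h\in L^2_M$ and $t\ge0$,
\begin{equation}\label{cov}
\lim_{\eps\to0}\E\big[\zeta_0(g)\zeta_t(h)\big]=\langle e^{t\cG}g,h\rangle\,.
\end{equation}
\end{Thm}

For $\sigma=0$ this is due to \cite{BGSS1,BGSS2}, with explicit rates. We need the case $\sigma\neq0$, and we give a complete proof.

\subsection{Structure of the paper}
Section~\ref{s3} introduces \emph{local observables}, which are sums over clusters of finitely many atoms, and shows that they are asymptotically Gaussian. Section~\ref{s4} shows that the evolution of a local observable during a time $\tau$ is close in $L^2$ to another local observable, where $\tau$ does not depend on the size of the clusters. As the flow is an isometry of $L^2$, this step can be repeated. Section~\ref{s5} identifies the covariance by Lanford's argument \cite{Lan} and proves Theorem~\ref{thm3}.

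Pulling observables back in time and using the invariant measure is the method of \cite{BGSS1,LB}. Their expansion in cumulants is classical \cite{GG}, and our clusters are those of \cite{BGSS4}. The simplification here is that we bound the coefficients by inclusion-exclusion and estimate only the measure of their support, so that recollisions never have to be counted.

In Section~\ref{s6} the body is released. We show that $\P_\eps$ is contiguous to $\Q_\eps$ and compute the limit of the density, following Le Cam's method \cite{LY}. This proves Theorem~\ref{thm1} without comparing individual trajectories. Section~\ref{s7} proves Theorem~\ref{thm2} by the moment method of \cite{BGL}.

\section{Local observables}\label{s3}

Throughout, $\eps$ is small and constants do not depend on it.

\begin{Def}
A family of sets $\mathcal S_\eps$ of $k$-tuples of atoms is \emph{thin} if the following holds for some $C$. Take any $k$-tuple, divide it into $r$ groups, and keep one group fixed. Then the translations of the other $r-1$ groups which bring the $k$-tuple into $\mathcal S_\eps$ form a set of measure at most $C\mu^{1-r}$ in $\T^{r-1}$.

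A \emph{local observable} is a finite sum of functionals
$$A(\xi)=\sum_{S\subset\xi,\ |S|=k}\varphi(S)\,,\qquad k\ge1,$$
where the symmetric kernel $\varphi=\varphi_\eps$ is uniformly bounded, is independent of the past rings, and vanishes outside a thin family of admissible $k$-tuples.
\end{Def}

For $k=1$ thinness is no restriction. Taking as groups a nonempty set $P$ and $\ell$ single atoms, we find
\begin{equation}\label{marg}
\sup_P\ \mu^\ell\int|\varphi(P\cup Z)|\,dZ\le C\,,\qquad |Z|=\ell=k-|P|\,.
\end{equation}

We use two standard facts on the Gibbs measure. Let $\chi_S$ be the indicator that $\xi\cup S$ is admissible. The first fact follows from the definition of the measure:
\begin{equation}\label{GNZ}
\E\sum_{S\subset\xi,\,|S|=k}f(S,\xi)=\frac{\mu^k}{k!}\int\E\big[\chi_S\,f(S,\xi\cup S)\big]\,dS\,.
\end{equation}
The second is the Poincar\'e inequality \cite{Wu,BCDP}: if $\frac{4\pi}3\mu\eps^3\le\frac12$, then
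\begin{equation}\label{Poinc}
\Var G\le2\mu\int\E\big[\chi_z\,|G(\xi\cup z)-G(\xi)|^2\big]\,dz\,.
\end{equation}
It expresses that the reversible birth and death dynamics has a spectral gap at least $1-\frac{4\pi}3\mu\eps^3$. This is the rate at which the natural coupling of two copies loses its discrepancies, and the velocities and clocks play no role in it. In particular $\E\,\zeta_t(h)^2\le2\|h\|^2_{L^2(dz)}$.

Combining \eqref{GNZ} and \eqref{Poinc}, we get for any symmetric kernel $\psi$ of order $n$
\begin{equation}\label{var}
\Var\Big(\mu^{-1/2}\sum_{S\subset\xi}\psi(S)\Big)\le2\sum_{j=1}^n\frac{\mu^{j-1}}{(j-1)!}\int_{|P|=j}\Big(\frac{\mu^{n-j}}{(n-j)!}\int|\psi(P\cup Z)|\,dZ\Big)^2dP\,.
\end{equation}
The right side is bounded if $\psi$ satisfies \eqref{marg}. Moreover, if $A$ is local and $|P|$ is bounded, then $D_PA:=A(\xi\cup P)-A(\xi)$ has moments of all orders, bounded uniformly in $P$. To see this, expand its powers, use \eqref{GNZ}, and integrate one cluster at a time with \eqref{marg}; this is possible since each cluster meets $P$.

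\begin{Lem}\label{static}
Let $A$ be a local observable with kernels $\varphi_k$. Along any sequence for which $\Var\widehat A$ converges, $\widehat A$ converges in law to the centered Gaussian with the limiting variance. Define $\Pi A$ by
$$\langle\Pi A,g\rangle:=\sum_k\frac{\mu^{k-1}}{k!}\int\varphi_k(S)\sum_{z\in S}g(z)\,dS\,,\qquad g\in L^2_M\,.$$
Then $\Pi A$ is bounded in $L^\infty$, and $\E[\zeta_0(g)\widehat A\,]-\langle\Pi A,g\rangle\to0$.
\end{Lem}

\begin{proof}
Let $G$ be $e^{i\beta\widehat A}$ with $\beta$ in a bounded set, or $\widehat{A'}$ with $A'$ local, and let $\bar G:=G-\E G$. The moments of $\sqrt\mu\,D_PG$ are bounded, and so is $\E|\bar G(\xi\cup P)|$. By \eqref{GNZ},
$$\E[\widehat AG]=\sum_k\frac{\mu^{k-1/2}}{k!}\int\varphi_k(S)\big(\E[\chi_SD_SG]+\E[\chi_S\bar G]\big)\,dS\,.$$
Let $n_S$ be the number of atoms of $\xi$ within distance $\eps$ of $S$. For admissible $S$ we have $|\chi_S-1+n_S|\le n_S(n_S-1)$, and \eqref{GNZ} gives $\E[n_S(n_S-1)|\bar G|]=O(\mu^2\eps^6)=O(\eps^2)$. Next,
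$$\E[\chi_z\bar G(\xi\cup z)]=\E[\chi_zD_zG]-\E[(1-\chi_z)\bar G]=O(\mu^{-1/2}+\mu\eps^3)=O(\eps)\,,$$
so $\E[n_S\bar G]=O(\eps^2)$ by \eqref{GNZ} again. Hence $\E[\chi_S\bar G]=O(\eps^2)$. Since $\E(1-\chi_S)=O(\eps)$ and $\mu^{k-1}\int|\varphi_k|\le C$, we conclude that
\begin{equation}\label{ibp}
\E[\widehat AG]=\sum_k\frac{\mu^{k-1/2}}{k!}\int\varphi_k(S)\,\E[D_SG]\,dS+o(1)\,.
\end{equation}
The choice $G=\zeta_0(g)$ gives the last claim for bounded $g$. It extends to $L^2_M$ by density, since $\Pi A$ is bounded by \eqref{marg}.

Now let $H:=\sum_k\frac{\mu^{k-1}}{k!}\int\varphi_k(S)D_SA\,dS$. By \eqref{ibp} and Taylor's formula,
$$\Var\widehat A=\E H+o(1)\,,\qquad \frac d{d\beta}\E\,e^{i\beta\widehat A}=-\beta\,\E\big[He^{i\beta\widehat A}\big]+o(1)\,.$$
By \eqref{marg}, $H$ is a constant plus $\mu^{-1}\sum_{\emptyset\ne S\subset\xi}\psi(S)$, where
$$|\psi(S)|\le C\sum_{k}\sum_{j\ge1}\mu^j\int_{|P|=j}|\varphi_k(P\cup S)|\,dP\,.$$
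These kernels satisfy \eqref{marg}, so $\Var H=O(1/\mu)$ by \eqref{var}. We may therefore replace $H$ by $\E H$ and integrate the differential equation.
\end{proof}

\section{Control of the collisions on one time step}\label{s4}

Let $A$ be a local observable with a single kernel $\varphi$, of order $k$, and let $0\le t\le\tau\le1$. By M\"obius inversion,
\begin{equation}\label{mob}
A(\Phi_t\xi)=\sum_{S\subset\xi}\varphi^t(S)\,,\qquad \varphi^t(S):=\sum_{S'\subset S}(-1)^{|S\setminus S'|}A(\Phi_tS')\,.
\end{equation}
Here $S'$ evolves in isolation, and $\varphi^t(S):=0$ if $S$ is not admissible. Whatever the number of collisions,
\begin{equation}\label{sup}
|\varphi^t(S)|\le2^nn^k\|\varphi\|_\infty\,,\qquad n=|S|\,.
\end{equation}

For an atom $z$ with $N(z)$ rings in $[0,1]$, let
$$\cE(z):=1+|v|^2+\sum_{\text{rings in }[0,1]}|w|^2\,,\qquad \varpi(z):=2^{N(z)}e^{\cE(z)/10}\,.$$
Then $\int\varpi^3dz<\infty$. We extend $\cE$ additively and $\varpi$ multiplicatively to configurations. In all the dynamics below, $|S|\le\cE(S)$, and the sum of the speeds of the atoms of $S$ is at most $\cE(S)$ on $[0,1]$.

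\begin{Prop}\label{step}
There is $\tau>0$, independent of $A$ and of $k$, such that for $t\le\tau$, $\ell\ge0$ and nonempty $P$,
\begin{equation}\label{pin}
\frac{\mu^\ell}{\ell!}\int_{|Z|=\ell}|\varphi^t(P\cup Z)|\,\varpi(Z)^2\,dZ\le C_A\,4^{|P|}\,\varpi(P)\,10^{-\ell}.
\end{equation}
Let $A_{n_0,\Lambda}$ be the sum \eqref{mob} restricted to the sets $S$ of at most $n_0$ atoms, each satisfying $\varpi(z)\le\Lambda$. Then $A_{n_0,\Lambda}$ is a local observable, and
\begin{equation}\label{approx}
\big\|\widehat A\circ\Phi_t-\widehat{A_{n_0,\Lambda}}\big\|_{L^2}\le C_A\big(2^{-n_0/2}+\Lambda^{-1/2}\big)\,.
\end{equation}
\end{Prop}

\subsection{Geometry of the clusters}

\begin{Lem}\label{support}
Divide an admissible configuration $S$ into disjoint \emph{units}. Let $\Delta$ be the sum of $A(\Phi_tS')$ over all unions $S'$ of units, with the sign $(-1)^{j}$ when $j$ units are omitted. If $\Delta\ne0$, there are a $k$-tuple $I\subset S$ and a partition of the units into blocks such that, when each block evolves in isolation on $[0,t]$:
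\begin{enumerate}
\item[(a)] the units of each block are connected by its collisions;
\item[(b)] $\varphi$ does not vanish on the state of $I$ at time $t$;
\item[(c)] each block meets $I$, or is linked to a block meeting $I$ by a chain of contacts.
\end{enumerate}
Two blocks are \emph{in contact} if two of their atoms, one from each, are at distance $\eps$ at some time in $[0,t]$.
\end{Lem}

\begin{proof}
A set of units has exactly one partition into blocks which satisfy (a) and have no contacts, namely the components of its collision graph. Writing $c_{BB'}$ for the indicator of a contact, this means that
\begin{equation}\label{one}
\sum_{\text{partitions satisfying (a)}}\ \prod_{\{B,B'\}}(1-c_{BB'})=1\,.
\end{equation}
Fix $I$. For a union of units $S_1$, let $f(S_1)$ be the value of $\varphi$ on the state of $I$ in $\Phi_tS_1$, provided that $I\subset S_1$ and that every component of $S_1$ meets $I$. Let $f(S_1)=0$ otherwise. The contribution of $I$ to $A(\Phi_tS')$ is
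$$\sum_{S_1\subset S'}f(S_1)\sum_{\substack{\text{partitions of }S'\setminus S_1\\ \text{satisfying (a)}}}\ \prod_B(1-c_{S_1B})\prod_{\{B,B'\}}(1-c_{BB'})\,.$$
Expand the products as a sum over graphs, and let $S_2$ be the union of the blocks connected to $S_1$. The other blocks sum to $1$ by \eqref{one}. The contribution of $I$ thus takes the form $\sum f(S_1)u(S_1,S_2)$, over disjoint $S_1,S_2\subset S'$. Here $u$ does not depend on $S'$, and it vanishes unless $S_2$ splits into blocks which satisfy (a) and are linked to $S_1$ by contacts. In the alternating sum over $S'$, only the terms with $S_1\cup S_2=S$ survive.
\end{proof}

To measure these configurations we translate groups of atoms, as in \cite{BGSS1}. Fix the velocities and clocks of $S$, and a colouring of its atoms. Fix also a \emph{pattern}, that is, a subset of the rings in $[0,t]$ which are declared accepted regardless of the positions. There are at most $\prod_{z\in S}2^{N(z)}$ patterns.

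A \emph{group} is a set of atoms with given relative positions at time $0$. It moves as if it were alone, following the pattern, and only atoms of the same colour collide. This motion commutes with translations. We set $\varphi^t=0$ on the null set of $S$ for which the hard sphere motion of some subset, with some pattern, is ill defined. Ill-defined motions then never have to be counted.

Start from $r$ groups, of which one is fixed and the others are translated. A list of pairs $\pi=(i_l,j_l)_{l\le q}$ is a \emph{merging sequence} if there are times $t_1\le\dots\le t_q$ in $[0,t]$ with the following property. At step $l$, the atoms $i_l$ and $j_l$ belong to different groups and are at distance $\eps$ at time $t_l$; these two groups are then replaced by their union.

\begin{Lem}\label{merge}
For each list $\pi$ of length $q$, let $\cO_\pi$ be a set of translations for which $\pi$ is a merging sequence. Assume that, for all relative positions inside the $r-q$ final groups, the remaining translations which lead to $\cO_\pi$ have measure at most $\kappa$. Then
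$$\sum_\pi|\cO_\pi|\le\frac\kappa{q!}\Big(\frac{2\pi\alpha\tau\,\cE(S)^2}\mu\Big)^q.$$
\end{Lem}

\begin{proof}
Use as variables the relative translations of the two groups merged at each step, together with the remaining translations. This change of variables preserves the measure. Given the first $l-1$ of them, the $l$-th is determined by $t_l$ and by the direction $\omega$ of the contact, with Jacobian $\eps^2|(v_{i_l}-v_{j_l})\cdot\omega|$. Integrating in $\omega$ and summing over the pair gives at most $2\pi\eps^2\cE(S)^2$. We integrate from the last step to the first, using the area formula. The ordered times contribute at most $\tau^q/q!$.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
\ \par\noindent{\bf Step 1.} {\it Proof of \eqref{pin}.}
Let $S=P\cup Z$ be admissible, with $n=|P|+\ell$ atoms. For nonempty $P'\subset P$, let $\Delta_{P'}$ be the sum of Lemma~\ref{support} whose units are $P'$ and the single atoms of $Z$. Since $\sum_{P'\subset P}(-1)^{|P\setminus P'|}=0$,
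$$\varphi^t(S)=\sum_{\emptyset\ne P'\subset P}(-1)^{|P\setminus P'|}\Delta_{P'}\,,\qquad |\Delta_{P'}|\le2^{\ell+1}n^k\|\varphi\|_\infty\,.$$
We bound the measure of the positions of $Z$ for which $\Delta_{P'}\ne0$. Fix the $k$-tuple $I$ of Lemma~\ref{support} and the pattern.

First give all atoms the same colour and start from the $\ell+1$ units. By (a), the collisions which join distinct clusters inside the blocks form a merging sequence, of some length $q_1$, whose final groups are the blocks. The partition is determined by this sequence, so no further sum over partitions is needed.

Next start from the blocks and give each its own colour. The contacts which join distinct clusters of blocks form a merging sequence, of some length $q_2$. By (c), each of the $r=\ell+1-q_1-q_2$ final groups meets $I$, so $r\le k$. By (b) and thinness, their translations lie in a set of measure at most $C\mu^{1-r}$.

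Applying Lemma~\ref{merge} twice, with $q=q_1+q_2$, we bound the measure by
$$C\,n^k\prod_{z\in S}2^{N(z)}\ \mu^{-\ell}\sum_{(\ell-k+1)_+\le q\le\ell}\frac{(4\pi\alpha\tau\,\cE(S)^2)^q}{q!}\,.$$
For $q\le\ell$ we have $\cE^{2q}/(q!\,\ell!)\le400^qe^{\cE/10}$. Also $n^{2k}\le C_k2^n$. Set $c:=1600\pi\alpha$ and assume $c\tau\le\frac12$. Then
$$\frac{\mu^\ell}{\ell!}\int_{\T^\ell}|\varphi^t(P\cup Z)|\,dx_Z\le C_A\,4^{|P|}(4c\tau)^\ell\,\varpi(P)\varpi(Z)\,,$$
where $C_A$ may depend on $\tau$. Multiply by $\varpi(Z)^2$ and integrate over the velocities and clocks. This gives \eqref{pin} as soon as $4c\tau L^{-3}\int\varpi^3dz\le\frac1{10}$.

\smallskip\noindent{\bf Step 2.} {\it Proof of \eqref{approx}.}
Apply \eqref{var} to the restriction of $\varphi^t$ to sets of size $n$, and bound one factor of the square by \eqref{pin}. We obtain at most
$$C_A\sum_{j=1}^n4^j\,10^{-(n-j)}\binom{n-1}{j-1}\frac{\mu^{n-1}}{(n-1)!}\int\varpi(S)|\varphi^t(S)|\,dS\,.$$
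By \eqref{pin} with $|P|=1$, this is at most $C_A(4.1/10)^{n-1}\le C_A2^{-n}$. If some atom of $S$ has $\varpi(z)>\Lambda$, we may insert a factor $\varpi(S)/\Lambda$, and the same computation gives $C_A2^{-n}/\Lambda$. Summing the $L^2$ norms over $n$ proves \eqref{approx}.

\smallskip\noindent{\bf Step 3.} {\it Locality.}
The kernels of $A_{n_0,\Lambda}$ are bounded by \eqref{sup}, and they are independent of the past rings. On their support $\cE(S)$ is bounded, and Lemma~\ref{support} applies with single atoms as units. There are boundedly many choices for the blocks, for $I$ and for the pattern. Fix them, and colour the atoms by their blocks.

Take any division of $S$ into $r$ groups. Merge the groups in chronological order, whenever atoms of two different groups come to distance $\eps$. Up to its next merging, each group moves as prescribed by the isolated evolution of the blocks. After $q$ mergings the final groups have no contact, so each of them meets $I$ by (a) and (c). By Lemma~\ref{merge} and the thinness of the support of $\varphi$, the translations have measure at most $C\sum_q\mu^{-q}\mu^{1-(r-q)}\le C\mu^{1-r}$. \qed

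\section{Convergence to the linearized Boltzmann equation}\label{s5}

Call a configuration $(x_i,v_i)_{i\le k}$ \emph{separated} if $x_i-sv_i\ne x_j-sv_j$ in $\T$ for all $i\ne j$ and all $s\ge0$. For a kernel $\varphi$ of order $k$, consider the image of $\mu^{k-1}|\varphi(S)|\,dS$ on the positions and velocities. By \eqref{marg} these measures are bounded, with uniformly bounded velocity moments. A local observable is \emph{incoming} if, for each of its kernels, all their weak limit points are carried by separated configurations. Observables of order $1$ are incoming.

\begin{Prop}\label{lanford}
Let $A$ be an incoming local observable and $t\le\tau$. Then the observables $A_{n_0,\Lambda}$ are incoming, and for every $g\in L^2_M$,
\begin{equation}\label{dual}
\E\big[\zeta_0(g)\,\widehat A\circ\Phi_t\big]-\E\big[\zeta_0(e^{t\cG}g)\,\widehat A\,\big]\longrightarrow0\,.
\end{equation}
\end{Prop}

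\begin{proof}
We may assume that $A$ has a single kernel $\varphi$, of order $k$, and that $g$ is bounded and continuous.

\smallskip\noindent{\bf Step 1.} {\it Iterated Duhamel formula.}
Let $|S|=n$. The function $t'\mapsto\varphi^{t-t'}(\Phi_{t'}S)$ is constant between the collisions of $S$. Let $S^-$ and $S^+$ be the configurations just before and just after a collision. In \eqref{mob}, this collision affects only the subsets which contain exactly one of the two colliding atoms. Therefore
$$\varphi^t(S)=\indc_{n=k}\,\varphi(\Phi_tS)+\sum_{\substack{\text{collisions of }S\\ \text{at times }t'\le t}}\ \sum_{z\text{ colliding}}\big[\varphi^{t-t'}(S^+\setminus z)-\varphi^{t-t'}(S^-\setminus z)\big].$$
Integrate against a bounded symmetric function $f$ of the positions and velocities. Parametrize $S$ by $t'$ and by the configuration at the collision. Since the flow preserves the measure, the Jacobian is $\eps^2$ times the normal relative speed. Iterating, we get
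\begin{equation}\label{duh}
\frac{\mu^{n-1}}{n!}\int\varphi^tf\,dS=\frac{\mu^{k-1}}{k!}\int\varphi(Z)\,(Q^\eps_{k,n}f)(Z)\,dZ\,,
\end{equation}
where $Q^\eps_{k,n}f$ is the usual integral of $f$ over pseudo-trajectories, defined as follows.

Start from $Z$ at time $t$ and follow the flow backward. At each of the times $t>t_1>\dots>t_{n-k}>0$, choose an atom $(x,v)$ and add a new atom at $x+\eps\omega$, with velocity $v_*$ and an independent clock, provided that no overlap is created. This addition has the signed weight $\alpha\,(v_*-v)\cdot\omega\,M(v_*)\,dv_*\,d\omega\,dt_j$. If the weight is positive, the pair is scattered. Finally $f$ is evaluated at time $0$.

Only past rings are used in this construction, and $\varphi$ does not depend on them, so we may average over them. Each atom then receives, at rate $\sigma(x)$ in backward time, a new velocity of law $M$. Let $Q^0_{k,n}$ be the same operator for point atoms, which are added at the position $x$ itself and do not otherwise collide.

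\smallskip\noindent{\bf Step 2.} {\it Absence of recollisions.}
Consider a pseudo-trajectory of $Q^0_{k,n}$ starting from a separated configuration. Free backward flight preserves separation. If $x_i\ne x_j$, the velocities $v_i$ for which the two backward rays meet form a countable union of curves, hence a null set. Separation is thus almost surely preserved when a velocity is resampled. At an addition, each of the two velocities is unchanged or has an absolutely continuous law, and their difference has an absolutely continuous law. Almost surely, the two rays therefore avoid the other rays, and meet each other only at their origin.

It follows that, for almost all parameters, two atoms never meet except when one is added to the other, and the final configuration is separated. Almost surely, moreover, no weight vanishes and no ring has $\vartheta=\sigma(x)$. Fix such parameters and let the starting points converge as $\eps\to0$. For small $\eps$, the pseudo-trajectory of $Q^\eps_{k,n}$ has no recollision and no overlap, and it accepts the same rings. Hence it converges to the limiting one.

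Extract a subsequence along which the measure $\mu^{k-1}|\varphi|\,dZ$ converges weakly on positions and velocities. If the limit is zero, the terms \eqref{duh} tend to zero. Otherwise we normalize, and use Skorokhod's representation to make the starting points converge almost surely to a separated configuration. The weights are bounded by a polynomial in the velocities involved, so they are uniformly integrable. This has two consequences. First, \eqref{duh} bounds $\mu^{n-1}|\varphi^t|\,dS$ by a multiple of the image of the absolute weights, so $A_{n_0,\Lambda}$ is incoming. Second, for continuous $f$ we may replace $Q^\eps_{k,n}$ by $Q^0_{k,n}$ in \eqref{duh}, with an error $o(1)$.

\smallskip\noindent{\bf Step 3.} {\it Summation of the series.}
Take $f=\sum_ig(x_i,v_i)$. Let $T_t$ be the semigroup generated by $\cG-\alpha\cL$. The backward motion maps such a sum to $\sum_iT_tg(x_i,v_i)$. An addition maps it to $\sum_i\alpha\cL g(x_i,v_i)$, because gain and loss cancel for the atoms which are not involved. Thus $Q^0_{k,n}f=\sum_{i\le k}g^{(n-k)}(x_i,v_i)$, where
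$$g^{(j)}:=\alpha^j\int_{t>t_1>\dots>t_j>0}T_{t-t_1}\cL\,T_{t_1-t_2}\cdots\cL\,T_{t_j}g\ dt_1\cdots dt_j\,.$$
Let $\|g\|_\beta:=\sup|g|e^{-\beta|v|^2}$. For $0\le\beta<\beta'\le\frac18$, the backward representation of $T_t$ and the conservation of energy give
$$\|T_tg\|_\beta\le C\|g\|_\beta\,,\qquad \|\cL g\|_{\beta'}\le C(\beta'-\beta)^{-1/2}\|g\|_\beta\,.$$
Hence $\|g^{(j)}\|_{1/8}\le C(Ct)^jj^{j/2}/j!$. The series $\sum_jg^{(j)}$ converges in $L^2_M$, also after multiplication by $1+|v|$. Its sum solves $\partial_tg=\cG g$, so it equals $e^{t\cG}g$.

By Lemma~\ref{static} and \eqref{approx}, the first term of \eqref{dual} is, up to $o(1)$, the sum over $n$ of the left sides of \eqref{duh}. The tails of this sum and the effect of the truncation are uniformly small by \eqref{pin}. The first term is thus $\langle\Pi A,e^{t\cG}g\rangle+o(1)$, and Lemma~\ref{static} gives \eqref{dual}.
\end{proof}

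\begin{proof}[Proof of Theorem \ref{thm3}]
By density we may take the functions $h,h_j$ bounded. Since $\Phi_t$ preserves the measure, Propositions~\ref{step} and~\ref{lanford} can be applied repeatedly. For every $t\ge0$ and $\delta>0$, we obtain an incoming local observable $A$ such that $\|\zeta_t(h)-\widehat A\|_{L^2}\le\delta$ for small $\eps$. The same then holds for linear combinations of the $\zeta_{t_j}(h_j)$, and Lemma~\ref{static} gives the Gaussian limit.

For $t=0$, \eqref{cov} follows from Lemma~\ref{static}. Assume that it holds at time $t$ for all $g$, and let $t'\le\tau$. With $A$ as above and errors $O(\delta)+o(1)$, \eqref{dual} gives
$$\E[\zeta_0(g)\zeta_{t+t'}(h)]\simeq\E[\zeta_0(g)\,\widehat A\circ\Phi_{t'}]\simeq\E[\zeta_0(e^{t'\cG}g)\,\widehat A\,]\simeq\E[\zeta_0(e^{t'\cG}g)\zeta_t(h)]\,.$$
Letting $\eps\to0$ and then $\delta\to0$ proves \eqref{cov} at time $t+t'$.
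\end{proof}

\section{Convergence to the generalized Langevin equation}\label{s6}

\subsection{The force on the frozen body}
We work under $\Q_\eps$. For $\psi(x,v,v')$ in $L^2(\sigma\,dx\,Mdv\,Mdv')$, consider the martingale
$$\cN_t(\psi):=\frac1{\sqrt\mu}\Big(\sum_{\text{scatterings in }[0,t]}\psi(x,v,v')-\int_0^t\sum_i\sigma(x_i)\int\psi(x_i,v_i,w)M(w)\,dw\,ds\Big).$$
Its variance is at most $t\|\psi\|^2$. By stationarity and the law of large numbers under the Gibbs measure, its bracket converges to $t\|\psi\|^2$, and Lindeberg's condition holds. It thus converges to a Brownian motion. We define
$$F^\eps(t):=\frac1{\sqrt\mu}\sum_{\text{scatterings in }[0,t]}B(x)^T(v-v')=\int_0^t\zeta_s(b)\,ds+\cN_t\big(B^T(v-v')\big)\,,$$
$$N^\eps:=\cN(B^Tv')\,,\qquad \tilde N^\eps:=\cN(-B^T\nabla\sigma/\sigma)\,.$$
The last integrand is square integrable because $\sqrt\sigma$ is Lipschitz.

\begin{Lem}\label{force}
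Under $\Q_\eps$, the triple $(F^\eps,N^\eps,\tilde N^\eps)$ converges in law to a continuous centered Gaussian process $(F,N,\tilde N)$. The process $F$ has covariance \eqref{FDT}. The processes $N$ and $\tilde N$ are independent Brownian motions, with covariances $\Gamma t$ and $\tilde\Gamma t$ for some matrix $\tilde\Gamma$. Moreover
\begin{equation}\label{dec}
F(t)=-N(t)+\int_0^t\!\!\int_0^{s}\cK(s-s')\Gamma^{-1}dN(s')\,ds+F^\perp(t)\,,
\end{equation}
where $F^\perp$ is independent of $(N,\tilde N)$.
\end{Lem}

\begin{proof}
The martingales are tight with continuous limits. So is the time integral, since $\zeta_s(b)$ is bounded in $L^2$.

We next approximate all these quantities in $L^2$ by linear combinations of the variables in Theorem~\ref{thm3}. For the time integral, Riemann sums will do, by \eqref{cov} and dominated convergence. For $\cN_t(\psi)$ we may take $\psi$ bounded and continuous, and write it as a compensated sum over rings. Divide $[0,t]$ into steps of length $\delta$. In $\psi$ and in the acceptance condition, replace $(x_i,v_i)$ by its value at the beginning of the step. This produces a sum $\sum_j\zeta_{j\delta}(h_\delta)$, where $h_\delta\in L^2(dz)$ depends on the rings in $[0,\delta]$. On average only $O(\mu\delta)$ atoms have a collision or a ring during a given step. By the martingale isometry, the error therefore vanishes with $\delta$, uniformly in $\eps$. Hence all limit points are Gaussian.

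It remains to compute the covariances. For $s\le t$ and $h\in L^2_M$, let $G_s(\xi)$ be the conditional mean of $\zeta_t(h)$ given the positions and velocities at time $s$. The covariation of $\cN(\psi)$ with the martingale $G_s$ has mean rate
$$\mu^{-1/2}\,\E\sum_i\sigma(x_i)\int\psi(x_i,v_i,w)\big(G_s(\xi^{v_i\to w})-G_s(\xi)\big)M(w)\,dw\,.$$
Exchanging $v_i$ and $w$ in the first term, we find
$$\E[\cN_s(\psi)\zeta_t(h)]=\int_0^{s\wedge t}\E[\zeta_{s'}(\psi^\flat)\zeta_t(h)]\,ds',\qquad \psi^\flat(x,v):=\sigma(x)\int\big(\psi(x,w,v)-\psi(x,v,w)\big)M(w)\,dw\,.$$
For $\psi=B^T(v-v')$, $B^Tv'$ and $-B^T\nabla\sigma/\sigma$, the function $\psi^\flat$ equals $-2b$, $b$ and $0$ respectively. The first martingale has limiting brackets $2\Gamma t$ with itself, $-\Gamma t$ with $N$, and $0$ with $\tilde N$; the bracket of $N$ and $\tilde N$ vanishes. With \eqref{cov}, this gives \eqref{FDT}, as well as $\E[F(t)\tilde N(s)^T]=0$ and
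$$\E[F(t)N(s)^T]=-\Gamma\,(t\wedge s)+\int_0^t\!\!\int_0^{t'\wedge s}\cK(t'-s')\,ds'dt'.$$
So the process $F^\perp$ defined by \eqref{dec} is uncorrelated with $(N,\tilde N)$, hence independent of it.
\end{proof}

\subsection{The change of measure}
Under $\Q_\eps$ we still define the motion of the body by \eqref{impulse}, although it does not act on the gas. Then $\P_\eps$ and $\Q_\eps$ are two laws on the same space, and $W^\eps$ is the same functional under both.

As long as $X$ is close to $0$, the momentum of the body and its angular momentum about the origin are together equal to $\sqrt\mu\,(\cI W_0+F^\eps)$. By Lemma~\ref{force} we thus have, uniformly on $[0,T]$ and in $\Q_\eps$-probability,
\begin{equation}\label{kin}
W^\eps=W_0+\cI^{-1}F^\eps+O(\mu^{-1/2})\,,\qquad R^{-1}(x-X)=x-\mu^{-1/2}B(x)Y^\eps+O(\mu^{-1})
\end{equation}
for bounded $x$. Set $\Theta^\eps:=(W^\eps,Y^\eps)$, taken with left limits, and $\mathcal J:=\operatorname{diag}(\Gamma,\tilde\Gamma)$.

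\begin{Lem}\label{LAN}
Let $\cD^\eps$ be the density, on $[0,T]$, of the absolutely continuous part of $\P_\eps$ with respect to $\Q_\eps$. In $\Q_\eps$-probability,
$$\log\cD^\eps=\int_0^T\Theta^\eps\cdot d(N^\eps,\tilde N^\eps)-\frac12\int_0^T\Theta^\eps\cdot\mathcal J\Theta^\eps\,dt+o(1)\,.$$
\end{Lem}

\begin{proof}
By tightness we may stop the process when $|W^\eps|$ exceeds a large constant. Let $p(v')$ and $p_0(v')=\sigma(x)M(v')$ be the intensities of the scatterings of an atom $(x,v)$ under the two laws. Let $\mathsf s:=(B^Tv',-B^T\nabla\sigma/\sigma)$ where $\sigma>0$, and $\mathsf s:=0$ elsewhere. Note that $\nabla\sqrt\sigma=0$ wherever $\sigma=0$. We expand $\sqrt\sigma$ using \eqref{kin}, and we expand the square root of the Gaussian density \eqref{scatt} in $L^2(dv')$. This gives
\begin{equation}\label{DQM}
\Big\|\sqrt p-\sqrt{p_0}\Big(1+\frac{\Theta^\eps\cdot\mathsf s}{2\sqrt\mu}\Big)\Big\|_{L^2(dv')}\le\frac{C(1+|v|)}\mu\,.
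\end{equation}
The squares of these errors, summed over the atoms and integrated in time, have mean $O(1/\mu)$.

On $\{p_0>0\}$ let $\mathsf h:=\sqrt{p/p_0}-1$. Write $\sum$ for the sum over the scatterings, and $\int$ for the integral in time and in $v'$, summed over the atoms. The formula for the density of a marked point process \cite[Chapter III, \S5]{JS} reads $\cD^\eps=e^{-\int(p-p_0)}\prod(1+\mathsf h)^2$, that is
$$\log\cD^\eps=2\Big(\sum\mathsf h-\int\mathsf hp_0\Big)+\sum\big(2\log(1+\mathsf h)-2\mathsf h\big)-\int\mathsf h^2p_0-\int p\,\indc_{p_0=0}\,.$$
By \eqref{DQM}, the last term tends to $0$. Also by \eqref{DQM}, replacing $\mathsf h$ with $\Theta^\eps\cdot\mathsf s/(2\sqrt\mu)$ changes the compensated sum, $\sum\mathsf h^2$ and $\int\mathsf h^2p_0$ by $o(1)$. The first term then becomes the stochastic integral in the statement.

Since $\mathsf s$ is square integrable, the maximum of $|\mathsf h|$ over the scatterings tends to $0$. The second term is therefore $-\sum\mathsf h^2+o(1)$. Finally $\Theta^\eps$ is tight with continuous limits. By the law of large numbers, both $\sum\mathsf h^2$ and $\int\mathsf h^2p_0$ are then equal to $\frac14\int_0^T\Theta^\eps\cdot\mathcal J\Theta^\eps dt+o(1)$.
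\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
On the probability space of Lemma~\ref{force}, with $W_0$ independent, set $W:=W_0+\cI^{-1}F$ and $\Theta:=(W,\int_0^\cdot W)$. The martingales $N^\eps$ and $\tilde N^\eps$ are bounded in $L^2$, so stochastic integrals against them converge jointly with their integrands \cite{KP}. Under $\Q_\eps$, the pair $(W^\eps,\cD^\eps)$ therefore converges in law to $(W,\cD)$, where
$$\cD:=\exp\Big(\int_0^T\Theta\cdot d(N,\tilde N)-\frac12\int_0^T\Theta\cdot\mathcal J\Theta\,dt\Big).$$
Condition on $(W_0,F^\perp)$. By \eqref{dec}, $\Theta$ is then a continuous Gaussian process adapted to the Brownian motion $(N,\tilde N)$. Novikov's criterion, applied on short intervals, shows that $\cD$ has conditional mean $1$.

Since $\cD^\eps\ge0$ has mean at most $1$, the family $\cD^\eps$ is uniformly integrable, and the singular part of $\P_\eps$ has vanishing mass. Under $\P_\eps$, the process $W^\eps$ thus converges to the law of $W$ weighted by $\cD$.

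By Girsanov's theorem, under the weighted law $N'(t):=N(t)-\int_0^t\Gamma W$ is a Brownian motion of covariance $\Gamma t$, independent of $(W_0,F^\perp)$. The law of the latter pair is unchanged. Let $F'$ be the right side of \eqref{dec} with $N'$ in place of $N$. It has covariance \eqref{FDT}, is independent of $W_0$, and
$$\cI\big(W(t)-W_0\big)=F(t)=F'(t)-\int_0^t\Gamma W+\int_0^t\!\!\int_0^s\cK(s-s')W(s')\,ds'ds\,.$$
This is \eqref{GLE}. As $\cK$ is bounded, this Volterra equation has a unique solution, whose moments grow at most exponentially.

For large $\lambda$, let $\mathsf G(\lambda):=(\lambda\cI+\gamma(\lambda))^{-1}$. The Laplace transform of $W$ is $\mathsf G(\lambda)(\cI W_0+\int_0^\infty e^{-\lambda t}dF')$. By \eqref{FDT}, the covariance of the transforms at $\lambda$ and $\lambda'$ equals
$$\mathsf G(\lambda)\Big(\cI+\frac{\gamma(\lambda)+\gamma(\lambda')}{\lambda+\lambda'}\Big)\mathsf G(\lambda')=\frac{\mathsf G(\lambda)+\mathsf G(\lambda')}{\lambda+\lambda'}\,.$$
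This is the double Laplace transform of $C(|t-t'|)$, where $C$ is the symmetric matrix function with transform $\mathsf G$. Hence $W$ is stationary and $C$ is bounded. Formula \eqref{Lap} extends to all $\lambda>0$ by analyticity. \qed

\section{Convergence to Brownian motion}\label{s7}

\subsection{The hydrodynamic limit}
Let $\cR_L(s)$ be defined by \eqref{resist} with $\T$ in place of $\R^3$.

\begin{Prop}\label{stokes}
For $s>0$, we have $\alpha\gamma(s/\alpha)\to\cR_L(s)$ as $\alpha\to\infty$, and $\cR_L(s)\to\cR(s)$ as $L\to\infty$.
\end{Prop}

\begin{proof}
Fix $U\in\R^6$ and let $\lambda=s/\alpha$. The function $g:=(\lambda-\cG)^{-1}(b\cdot U)$ solves
\begin{equation}\label{res}
\lambda g+v\cdot\nabla_xg-\alpha\cL g+\sigma(g-\rho_g-v\cdot BU)=0\,.
\end{equation}
With $u_g:=\int vgM\,dv$, we have $\gamma(\lambda)U=\int\sigma B^T(BU-u_g)\,dx$. Testing \eqref{res} against $g$ gives
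\begin{equation}\label{energy}
U\cdot\gamma(\lambda)U=\lambda\|g\|^2+\alpha\langle-\cL g,g\rangle+\big\|\sqrt\sigma\,(g-\rho_g-v\cdot BU)\big\|^2.
\end{equation}
Let $u'\in H^1(\T)$ be divergence free and equal to $BU'$ on $\Sigma$, for some $U'\in\R^6$. Such fields exist for every $U'$, as one sees by cutting off a vector potential. Testing \eqref{res} against $v\cdot u'$ gives
\begin{equation}\label{mom}
\alpha\,U'\cdot\gamma(\lambda)U=s\int u_g\cdot u'-\int\mathsf T_\alpha:\nabla u'\,,\qquad \mathsf T_\alpha:=\alpha\int\mathsf A\,gM\,dv\,.
\end{equation}

Let $g^\perp$ be the component of $g$ orthogonal to $\operatorname{Ker}\cL$, and let $\mathsf e:=\alpha U\cdot\gamma(\lambda)U$. By \eqref{energy} and the spectral gap, $\|g\|^2+\alpha^2\|g^\perp\|^2\le C\mathsf e$. By \eqref{mom} with $U'=U$, we have $\mathsf e\le C(\|g\|+\alpha\|g^\perp\|)$. Hence $\mathsf e\le C$. It follows that $g$ and $\mathsf T_\alpha$ are bounded in $L^2$, that $g^\perp\to0$, and that the last term of \eqref{energy} tends to $0$.

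Along a subsequence, $\mathsf T_\alpha\rightharpoonup\mathsf T$ and $g\rightharpoonup g_0$, where $g_0(x,\cdot)\in\operatorname{Ker}\cL$. The field $u:=u_{g_0}$ equals $BU$ on $\Sigma$. It is divergence free, because integrating \eqref{res} in $v$ gives $\lambda\rho_g+\Div u_g=0$. Now test \eqref{res} against $\tilde{\mathsf A}(v):\Psi(x)$, with $\Psi$ smooth. In the limit,
$$\int\mathsf T:\Psi=\big\langle g_0,\,v\cdot\nabla_x(\tilde{\mathsf A}:\Psi)\big\rangle\,.$$
By parity, only the part $u\cdot v$ of $g_0$ contributes. By isotropy,
$$\int v_kv_l\tilde{\mathsf A}_{ij}M\,dv=\nu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big)\,.$$
So $\mathsf T=-\nu(\nabla u+\nabla u^T)$, and $u\in H^1$ by Korn's identity. Then \eqref{mom} becomes
$$\lim\alpha\,U'\cdot\gamma(\lambda)U=\int s\,u\cdot u'+\nu\nabla u:\nabla u'\,.$$
With $U'=0$, this says that $u$ is the minimizer defining $\cR_L(s)$. With $u'=u$, it gives the first claim.

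For the second claim, the minimizers on the tori are bounded in $H^1$, so $\liminf\cR_L\ge\cR$ by weak lower semicontinuity. Conversely, cut off the minimizer on $\R^3$ in a large annulus, and correct its divergence there with Bogovskii's operator \cite[\S III.3]{Gal}. The change in $H^1$ is bounded by the $H^1$ norm of the minimizer outside a large ball. We obtain compactly supported competitors, so $\limsup\cR_L\le\cR$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
The process $\alpha^{-1}Y(\alpha t)=\int_0^tW(\alpha t')\,dt'$ is centered Gaussian with stationary increments. Since $C$ is symmetric, its law is determined by its variance matrix $\cV(t)$. By \eqref{Lap},
$$\int_0^\infty e^{-st}\cV(t)\,dt=\frac2{s^2}\big(s\cI+\alpha\gamma(s/\alpha)\big)^{-1}.$$
Also $\cV(t)\le t^2\cI^{-1}$, which gives tightness and the equicontinuity of $\cV$. Proposition~\ref{stokes} identifies the successive limits and proves \eqref{hydro}.

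By \eqref{resist}, $\cR(s)$ decreases to $\cR(0)$ as $s\to0$, and $\cR(0)$ is positive definite by Sobolev's inequality. The Laplace transform of the variance of $\theta^{-1/2}\cY(\theta t)$ thus tends to $2s^{-2}\cR(0)^{-1}$, which is the transform of $2\cR(0)^{-1}t$.

It remains to check tightness. Integrate the inequality
$$\frac{2(1-\cos\omega t)}{\omega^2}\le\frac5{t^{-2}+\omega^2}$$
against the spectral measure of $W(\alpha\,\cdot)$. This gives $\cV(t)\le5t\,\big(\cI/t+\alpha\gamma(1/(\alpha t))\big)^{-1}$. In the limit, $\E[\cY(t)\cY(t)^T]\le5t\,\cR(0)^{-1}$. Since the increments are Gaussian and stationary, Kolmogorov's criterion applies uniformly in $\theta$. \qed

\section{Conclusion and open problems}

A macroscopic body depends chaotically on every atom it has met, but its influence on the \emph{law} of the gas has bounded entropy. Our proof rests on this observation. The order one perturbations caused by the body are absorbed by a change of measure, and the gas can be studied with the body at rest. The diffusion coefficient obtained at small Knudsen number keeps no trace of the scattering rate, and is fixed by the shape of the body and the elastic collisions between atoms.

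The change of measure requires both the place of a scattering and the outgoing velocity to be random. For an impenetrable body, and in particular for the specular reflection of \cite{BGSR}, the laws $\P_\eps$ and $\Q_\eps$ are mutually singular, and the problem remains open. We expect an equation of the type \eqref{GLE} to hold there too, with a slip boundary condition in the hydrodynamic limit when the reflection is specular. Our limits are also successive and come without a rate. It would be interesting to let $\alpha$ grow like a power of $1/\eps$, and to reach the times at which the body moves by its own diameter.

\end{document}
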